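\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global bilinear controllability in optimal time]{Global exact bilinear controllability of a degenerate wave equation in optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation
$$w_{tt}-(x^\alpha w_x)_x=p(t)\mu(x)w,\qquad 0<x<1,\quad 0\le\alpha<2,$$
with Neumann conditions and one scalar control $p\in L^2(0,T)$, is known to be exactly controllable near the ground state when $T>T_0=\frac4{2-\alpha}$. We prove global exact controllability in the same state space and find the optimal times. For a generic potential $\mu$ (with $\mu'(0)=0$ if $\alpha=0$), and for an explicit class containing $\mu(x)=x^{2-\alpha}$,
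\begin{itemize}
\item all pairs of states with full support can be joined in time $T$ if and only if $T>T_0$;
\item all nonzero states can be reached from the ground state in time $T$ if and only if $T\ge\frac32T_0$;
\item all pairs of nonzero states can be joined in time $T$ if and only if $T\ge2T_0$.
\end{itemize}
The classical wave equation, $\alpha=0$, is included. The proof uses the smoothing effect of large pulses, polynomials with real roots, and a local result along a resonant standing wave in which smallness is required only in a weaker norm.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and statement of the problem}\hfill

A bilinear control acts on a coefficient of an equation, so its effect is proportional to the state. We study the degenerate string
\begin{equation}\label{eq}
\begin{cases}
w_{tt}-(x^\alpha w_x)_x=p(t)\mu(x)w, & x\in(0,1),\ t\in(0,T),\\
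(x^\alpha w_x)(t,0)=0,\quad w_x(t,1)=0, & t\in(0,T),\\
(w,w_t)(0,\cdot)=W_0,
\end{cases}
\end{equation}
where $\alpha\in[0,2)$, the real potential $\mu$ is fixed, and $p\in L^2(0,T;\R)$ is the only control.

By the theorem of Ball, Marsden and Slemrod \cite{BMS}, exact controllability fails in every Sobolev state space on which the control operator is bounded. Two ways around this obstruction have been developed for waves.
\begin{itemize}
\item \emph{Local exact controllability in a smaller space.} For $\alpha=0$, Beauchard \cite{B} proved that an $H^3\times H^2$ neighbourhood of the ground state $(1,0)$ is reachable when $T>2$; see also \cite{BL}. Cannarsa, Martinez and Urbani \cite{CMU} extended this to all $\alpha\in[0,2)$, for generic $\mu$, with the threshold
$$T_0=\frac4{2-\alpha}.$$
The negative results of \cite{B,CMU} for $T<T_0$ concern small controls.
\item \emph{Global approximate controllability.} The case of a constant potential and data with no vanishing mode goes back to \cite{BMS}. On the torus $\mathbb T^d$, with $2d+1$ controls, Pozzoli \cite{P} obtained it in small time from a dense set of data. With the same controls, Beauchard, Perrin and Pozzoli \cite{BPP} showed for the Klein--Gordon equation in dimension $d\le2$ that the minimal time from a nonzero datum in $H^1\times H^1$ is the radius of the largest ball on which it vanishes.
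\end{itemize}
For bilinear Schr\"odinger equations, global exact controllability is known in large time \cite{N10} and, with several controls, in small time \cite{BDR,N26}.

Here we prove a result for \eqref{eq} which is both global and exact. The zero state is an equilibrium for every control, so it has to be excluded. We show that, for generic $\mu$, any two other states of the space used in \cite{B,CMU} can be joined as soon as
$$T>T_0+\rho(W_0)+\rho(W_1),$$
where $\rho(W)$ is the time a wave needs to spread from the support of $W$ over the whole interval (Theorem \ref{thm-main}). The size of the states plays no role. In particular, the local threshold $T_0$ is also the global one for states with full support. A negative result, valid for controls of any size (Theorem \ref{thm-neg}), then gives the three optimal times listed in the abstract (Theorem \ref{thm-times}).

The proof has the following ingredients.
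\begin{itemize}
\item \emph{Reachability up to a factor.} The equation is linear in the state, so we may aim at a large multiple of a target. After normalization, a large pulse acts as $(w,v)\mapsto(0,\mu w)$. This map gains one derivative, and it turns weak approximation into strong approximation.
\item \emph{Polynomials with real roots.} In arbitrarily short time, the velocity of a state $(0,v)$ can be multiplied by $P(\mu)$ whenever $P$ has only real roots. Any polynomial acquires this property after addition of a large Chebyshev polynomial of high degree, and the added term tends weakly to zero.
\item \emph{A standing wave.} We join states close to $(0,\bar v)$ and $(0,-\bar v)$ along half a period of a standing wave. This half period is slightly longer than $T_0$. The approximate step is accurate only in $H^2\times H^1$, so we prove exact controllability in $H^3\times H^2$ under a smallness condition in $H^2\times H^1$.
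\item \emph{A resonance.} Pulses only produce velocities which vanish at the zeros of $\mu$. We impose this on $\bar v$ by adding a resonant high mode.
\end{itemize}

Several tools come from earlier work. The combination of approximate control, local exact control and time reversal is used in \cite{N10}. Short pulses for waves appear in \cite{P}, following \cite{DN}. The analogue of $\rho$ and the spreading of nonnegative velocities appear in \cite{BPP}. The hidden regularity estimate is due to \cite{BL,B,CMU}. Simultaneous estimates of a bilinear control in strong and weak norms were developed for the Schr\"odinger equation by Bournissou \cite{Bo}. The use of a smooth time weight to preserve regularity follows \cite{EZ}.

\subsection{Plan of the paper}
\begin{itemize}
\item Section \ref{sec-setting} contains the functional setting, and section \ref{sec-results} the main results with three intermediate propositions.
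\item Section \ref{sec-wp} proves the statements of section \ref{sec-setting}.
\item Sections \ref{sec-approx}, \ref{sec-local} and \ref{sec-waves} prove the three intermediate propositions.
\item Section \ref{sec-global} proves the positive result, and section \ref{sec-neg} the negative result and the optimality of the times.
\end{itemize}

\section{Functional setting and well-posedness}\label{sec-setting}

\subsection{Spaces and operators}\hfill

Set
$$L=\frac2{2-\alpha}=\frac{T_0}2,\qquad r=Lx^{1/L}\in[0,L].$$
The variable $r$ is the travel time from $x=0$. We regard functions of $x$ also as functions of $r$, and primes on such functions denote $x$-derivatives. Then
$$\partial_r=x^{\alpha/2}\partial_x,\qquad dx=(r/L)^{L-1}dr,\qquad Au:=(x^\alpha u')'=u_{rr}+\frac{L-1}r\,u_r,$$
and
\begin{equation}\label{liouville}
r^{\frac{L-1}2}Au=(\partial_r^2-U)\bigl(r^{\frac{L-1}2}u\bigr),\qquad U(r)=\frac{(L-1)(L-3)}{4r^2}.
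\end{equation}
We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2=L^2((0,1),dx)$. Consider the following spaces, with their graph norms:
\begin{gather*}
H^1_\alpha=\{u\in L^2:\ u_r\in L^2\},\qquad
V=\{u\in H^1_\alpha:\ Au\in L^2,\ (x^\alpha u')(0)=0\},\\
D(A)=\{u\in V:\ u'(1)=0\}.
\end{gather*}
The operator $-A$ on $D(A)$ is self-adjoint and nonnegative, with form domain $H^1_\alpha$ \cite[section 2]{CMU}. Put
$$\cH^s=D\bigl((1-A)^{s/2}\bigr),\qquad X^s=\cH^s\times\cH^{s-1},$$
negative orders being defined by duality. Thus $\cH^1=H^1_\alpha$, $\cH^2=D(A)$, and $X^3$ is the state space $H^3_{(0)}\times D(A)$ of \cite{CMU}.

Let $I_\alpha=[0,1]$ if $\alpha<1$, and $I_\alpha=(0,1]$ if $\alpha\ge1$. By the Cauchy--Schwarz inequality and Ascoli's theorem, restriction from $\cH^1$ to $C(E)$ is compact for every compact $E\subset I_\alpha$.

The Banach space of potentials is
$$\cP=\{\mu\in V:\ \mu_r\in L^\infty,\ \text{and }A\mu\in L^\infty\text{ if }\alpha\ge1\}.$$
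For $\alpha>0$ this is the space $V^2_\alpha$ of \cite{CMU}. For $\alpha=0$ it is $\{\mu\in H^2(0,1):\mu'(0)=0\}$. It embeds in $C[0,1]$, and in $C^1[a,1]$ for $a>0$. We have $A(\mu u)=\mu Au+2\mu_ru_r+uA\mu$, and $\cH^1\subset L^\infty$ when $\alpha<1$. Hence
\begin{equation}\label{mult}
\|\mu u\|_{\cH^1}\le C\|\mu\|_\cP\|u\|_{\cH^1},\qquad \|\mu u\|_V\le C\|\mu\|_\cP\|u\|_{\cH^2}.
\end{equation}

For $W=(w,w_t)$, equation \eqref{eq} reads $\dot W=\cA W+p\cB W$, where
$$\cA(w,v)=(v,Aw),\qquad \cB(w,v)=(0,\mu w).$$
Note that $\cB^2=0$ and that $\cB$ is bounded from $X^1$ to $X^2$. For $W=(w,v)$ we write $\check W=(w,-v)$. If $p$ steers $W_0$ to $W_1$ in time $T$, then $p(T-\cdot)$ steers $\check W_1$ to $\check W_0$.

\subsection{The spectrum with a constant control}\hfill

We use the following facts from \cite[Propositions 3.1, 3.2 and Lemmas 5.1, 5.2]{CMU}. The operator $-A$ has an orthonormal basis of eigenfunctions $(\Phi_n)_{n\ge0}$ with eigenvalues $\Omega_n^2$. Here $\Omega_0=0$ and, for $n\ge1$, $L\Omega_n$ is the $n$-th positive zero of the Bessel function $J_{L/2}$. One can take $\Phi_n(1)=\sqrt{2/L}$ for $n\ge1$. If $\alpha<1$, then $\liminf|\Phi_n(0)|>0$.

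Monotonicity of the zeros with respect to the order, and McMahon's formula \cite[Chapter XV]{W}, give
\begin{equation}\label{Omega}
\Omega_1\ge\frac\pi L,\qquad \Omega_n=\frac\pi L\Bigl(n+\frac{L-1}4\Bigr)+O(1/n).
\end{equation}
From \eqref{liouville} and variation of constants starting at $r=L$,
\begin{equation}\label{Phi}
\Phi_n=\sqrt{2/L}\,(L/r)^{\frac{L-1}2}\bigl(\cos\Omega_n(L-r)+O(1/n)\bigr)
\end{equation}
locally uniformly for $r\in(0,L]$.

Given $p_0\in\R$ and $\mu\in\cP$, set $H=-A-p_0\mu$ and $\cA_0=\cA+p_0\cB$. The eigenvalues $\lambda_0<\lambda_1<\cdots$ of $H$ on $D(A)$ are simple, by uniqueness for the Cauchy problem at $x=1$. Let $\phi_n$ be the normalized eigenfunctions with $\phi_n(1)>0$, and put
$$\omega_n=\sqrt{\lambda_n}\quad(\text{when }\lambda_n>0),\qquad \beta_{jn}=\langle\mu\phi_j,\phi_n\rangle.$$
By perturbation theory \cite[Chapter VII]{K}, $\lambda_n$ and $\phi_n\in\cH^2$ are continuous in $(p_0,\mu)$ and real analytic in $p_0$, and $\partial_{p_0}\lambda_1=-\beta_{11}$. By \eqref{mult}, for integers $-1\le s\le3$, equivalent norms on $\cH^s$ are obtained by using $H$ in place of $-A$. Integration by parts gives
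\begin{equation}\label{green}
\lambda_n\langle g,\phi_n\rangle=g'(1)\phi_n(1)+\langle Hg,\phi_n\rangle\qquad(g\in V),
\end{equation}
where $H$ acts as a differential expression.

\begin{Proposition}\label{prop-spec}
As $n\to\infty$, we have $\omega_n=\Omega_n+O(1/n)$, and $\phi_n-\Phi_n\to0$ both in $L^2$ and locally uniformly on $I_\alpha$. These limits are uniform for $(p_0,\mu)$ in bounded subsets of $\R\times\cP$.
\end{Proposition}

\subsection{Hidden regularity and pulses}\hfill

\begin{Proposition}\label{prop-wp}
Let $\mu\in\cP$, $p_0\in\R$ and $T>0$.

a) If $f\in L^2(0,T)$ and $g\in C([0,T];V)$, then
$$t\mapsto\int_0^tf(s)e^{-s\cA_0}(0,g(s))\,ds\quad\text{and}\quad t\mapsto\int_0^tf(s)e^{-s\cA_0}(g(s),0)\,ds$$
belong to $C([0,T];X^3)$ and $C([0,T];X^2)$ respectively, with norms at most $C\|f\|_{L^2}\sup_s\|g(s)\|_V$.

b) For $s=1,2,3$, problem \eqref{eq} has a unique solution in $C([0,T];X^s)$, which depends continuously on $(W_0,p)\in X^s\times L^2(0,T)$.

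c) As $\sigma\to0^+$, $e^{\sigma\cA+c\cB}\to e^{c\cB}=I+c\cB$ strongly on $X^1$ and on $X^2$, uniformly for bounded $c$.
\end{Proposition}

The operator $e^{\sigma\cA+c\cB}$ is the propagator of the constant control $c/\sigma$ over a time $\sigma$.

\section{Main results}\label{sec-results}

\subsection{Global exact controllability}\hfill

For $W\in X^3\setminus\{0\}$, regard $\supp W$ as a subset of $[0,L]$ and define
$$\rho(W)=\max_{r\in[0,L]}\dist(r,\supp W).$$
Then $0\le\rho(W)<L$, and $\rho(W)=0$ exactly when $W$ has full support.

Let $\mathcal G$ be the set of $\mu\in\cP$ with the following property: for all $W_0,W_1\in X^3\setminus\{0\}$ and all
\begin{equation}\label{time}
T>T_0+\rho(W_0)+\rho(W_1),
\end{equation}
some $p\in L^2(0,T)$ steers \eqref{eq} exactly from $W_0$ to $W_1$ in time $T$. We also introduce the condition
\begin{itemize}
\item[(H)] $\mu'\ne0$ almost everywhere, and $x\mapsto\bigl(\mu(x),x^{\alpha/2}|\mu'(x)|\bigr)$ is one-to-one outside a null set.
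\end{itemize}

\begin{Theorem}\label{thm-main}
Let $\alpha\in[0,2)$.

a) If $\mu\in\cP$ satisfies {\rm(H)}, $\mu'(1)\neq0$, and $\mu$ has at most one zero in $[0,1]$, then $\mu\in\mathcal G$.

b) The set $\mathcal G$ contains a dense $G_\delta$ subset of $\cP$.
\end{Theorem}

Part a) applies to every $\mu\in\cP$ whose derivative does not vanish on $(0,1]$. In particular it applies to the example $\mu(x)=x^{2-\alpha}$ of \cite{CMU}.

\subsection{A negative result and the optimal times}\hfill

For $\delta\in[0,L)$, let $X^3_\delta$ be the closed subspace of states $(w,v)\in X^3$ such that $w=0$ for $r\ge L-\delta$ and $v=0$ for $r>L-\delta$. For $\delta=0$ the only condition is that $w$ vanishes at $x=1$.

\begin{Theorem}\label{thm-neg}
Let $\mu\in\cP$, $\delta\in[0,L)$ and $W_1\in X^3$. Assume either that $T<T_0+\delta$, or that $T\le T_0+2\delta$ and $W_1\in X^3_\delta$. Then the states $W_0\in X^3_\delta$ which can be steered to $W_1$ by a control in $L^2(0,T)$ form a meagre subset of $X^3_\delta$.
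\end{Theorem}

\begin{Theorem}\label{thm-times}
Let $\mu\in\mathcal G$ and $T>0$.

a) All pairs of states of $X^3$ with full support can be joined in time $T$ if and only if $T>T_0$.

b) Let $W_0\in X^3$ have full support, for instance $W_0=(1,0)$. The set reachable from $W_0$ in time $T$ equals $X^3\setminus\{0\}$ if and only if $T\ge\frac32T_0$.

c) All pairs of nonzero states of $X^3$ can be joined in time $T$ if and only if $T\ge2T_0$.
\end{Theorem}

We do not claim that \eqref{time} is optimal for each individual pair of states, and we do not estimate the cost of the controls.

\subsection{Intermediate results}\hfill

Throughout, $Z$ denotes a closed ball of a finite-dimensional space. The parameter $z\in Z$ will be used to adjust finitely many low modes.

\begin{Proposition}\label{prop-approx}
Assume {\rm(H)}. Let $W_0\in X^3\setminus\{0\}$, $t>\rho(W_0)$, $\varepsilon>0$, and let $g:Z\to\cH^1$ be affine. For every sufficiently large $K>0$, there is a continuous map $Z\ni z\mapsto p_z\in L^2(0,t)$ such that the corresponding solutions starting from $W_0$ satisfy
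$$\sup_{z\in Z}\bigl\|K^{-1}W_z(t)-(0,\mu g(z))\bigr\|_{X^2}<\varepsilon.$$
\end{Proposition}

We say that $\mu$ has property $(C_\ell)$ if there are a ball $Z$, affine maps $g^\pm:Z\to\cH^1$ and $\varepsilon>0$ for which the following holds. Whenever $W^\pm:Z\to X^3$ are continuous and
$$\sup_{z\in Z}\|W^\pm(z)-(0,\mu g^\pm(z))\|_{X^2}\le\varepsilon,$$
there are $z\in Z$ and $p\in L^2(0,\ell)$ such that $p$ steers $W^-(z)$ to $W^+(z)$ in time $\ell$. No bound on $W^\pm$ in $X^3$ is imposed.

An \emph{admissible standing wave} for $\mu$ is a solution of the form
\begin{equation}\label{wave}
\bar w(t)=\sin(\omega_1t)\,\phi_1+\frac hM\sin(M\omega_1t)\,\phi_k,\qquad h\in\R,
\end{equation}
associated with a constant control $p_0$, such that:
\begin{itemize}
\item[(S1)] $\mu'(1)\neq0$ and $0<\omega_1<\pi/T_0$;
\item[(S2)] the set $\Sigma=\mathbb N\cap\{\omega_n/\omega_1:n\ge1\}$ contains no two numbers differing by $2$, and $\beta_{1n}\ne0$ whenever $\omega_n/\omega_1\in\Sigma$;
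\item[(S3)] $M=\omega_k/\omega_1$ is an odd integer, $M>1$, and $|h|\phi_k(1)<M\phi_1(1)\cos(\omega_1L)$;
\item[(S4)] $\mu$ has finitely many zeros, and $\phi_1+h\phi_k$ vanishes at those which lie in $I_\alpha$.
\end{itemize}
Its half period is $\ell=\pi/\omega_1>T_0$.

\begin{Proposition}\label{prop-local}
If $\mu_0\in\cP$ has an admissible standing wave with half period $\ell$, then every $\mu$ in a neighbourhood of $\mu_0$ in $\cP$ has property $(C_\ell)$.
\end{Proposition}

\begin{Proposition}\label{prop-waves}
Let $T_1>T_0$. An admissible standing wave with half period $\ell<T_1$ exists

a) for every $\mu\in\cP$ with $\mu'(1)\ne0$ and at most one zero in $[0,1]$;

b) for every $\mu$ in a dense subset of $\cP$.
\end{Proposition}

\section{Functional setting: proof of Propositions \ref{prop-spec} and \ref{prop-wp}}\label{sec-wp}

\subsection{Proof of Proposition \ref{prop-spec}}\hfill

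The min-max principle gives $|\lambda_n-\Omega_n^2|\le\|p_0\mu\|_\infty$. This proves the first claim and shows that $(-A-\Omega_n^2)\phi_n$ is bounded in $L^2$. By \eqref{Omega}, $|\Omega_m^2-\Omega_n^2|\ge c(m+n)$ for $m\neq n$. So the component of $\phi_n$ orthogonal to $\Phi_n$ is $O(1/n)$ in $L^2$ and $O(1)$ in $\cH^1$, and $|\langle\phi_n,\Phi_n\rangle|=1+O(n^{-2})$.

With a suitable sign, $\phi_n\mp\Phi_n$ is therefore bounded in $\cH^1$ and tends to zero in $L^2$. By compactness it tends to zero locally uniformly on $I_\alpha$. Evaluation at $x=1$ determines the sign. All the bounds are uniform for bounded $(p_0,\mu)$. \qed

\subsection{Proof of Proposition \ref{prop-wp}}\hfill

We recall Ingham's inequalities \cite[Chapter 4]{KL}. If real numbers $\xi_n$ are at mutual distance at least $\gamma>0$ and $I$ is a bounded interval, then
\begin{equation}\label{ingham}
\int_I\Bigl|\sum c_ne^{i\xi_nt}\Bigr|^2dt\le C\sum|c_n|^2.
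\end{equation}
The reverse inequality, with another constant, holds when $|I|>2\pi/\gamma$.

Both estimates in a) amount to an $\ell^2$ bound, over large $n$, for
$$\lambda_n\int_0^tf(s)\langle g(s),\phi_n\rangle e^{\pm i\omega_ns}\,ds.$$
Insert \eqref{green}. The numbers $\phi_n(1)$ are bounded and $|g'(s,1)|\le\|Ag(s)\|_{L^2}$, so the boundary term is controlled by the dual form of \eqref{ingham}. The other term is controlled by the inequalities of Minkowski and Bessel. Applying the estimate to $f\mathbf 1_{[t,t']}$ gives continuity in time.

Part b) is standard for $s=1,2$, since $\cB$ is bounded on these spaces. The case $s=3$ follows from the case $s=2$, Duhamel's formula, \eqref{mult}, and a) with $g=\mu w$.

For c), the function $Y(s)=e^{s(\sigma\cA+c\cB)}W$ satisfies
$$Y(s)=e^{s\sigma\cA}W+c\int_0^se^{(s-s')\sigma\cA}\cB Y(s')\,ds'.$$
Since $e^{s\sigma\cA}\to I$ strongly, uniformly for $s\in[0,1]$, Gronwall's lemma gives the result. \qed

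\section{Reachability up to a factor: proof of Proposition \ref{prop-approx}}\label{sec-approx}

After rescaling $p$ and $g$, we may assume that $|\mu|\le1$ and $|\mu_r|\le1$. Since $\mu$ is $C^1$ on $(0,1]$ and $\mu'\ne0$ a.e., the preimage under $\mu$ of a null set is null. In particular $\mu\neq0$ a.e. Let $\mathsf T_N(m)=\cos(N\arccos m)$ be the Chebyshev polynomials. The Riemann--Lebesgue lemma gives
\begin{equation}\label{RL}
e^{iN\mu}\rightharpoonup0,\qquad \mathsf T_N(\mu)\rightharpoonup0\qquad\text{weakly-$*$ in }L^\infty\text{ as }N\to\infty.
\end{equation}

\subsection{Elementary operations}\hfill

For $t>0$, let $\mathcal C_t$ be the set of $F\in C(Z;X^1)$ with the following property. For every $\varepsilon>0$ there are $s>0$ with $|s-t|<\varepsilon$, a real number $c$, and a continuous family of controls $p_z\in L^2(0,s)$, such that the solutions starting from $W_0$ satisfy
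$$\sup_z\|cW_z(s)-F(z)\|_{X^1}<\varepsilon.$$
These sets are stable under multiplication by scalars. If $F_j\in\mathcal C_{t_j}$, $t_j\to t$ and $F_j\to F$ uniformly, then $F\in\mathcal C_t$.

Let $F\in\mathcal C_t$. Free evolution gives $e^{\tau\cA}F\in\mathcal C_{t+\tau}$ for $\tau>0$. Proposition \ref{prop-wp} c) gives $e^{a(z)\cB}F\in\mathcal C_t$ for every $a\in C(Z;\R)$. Consequently
$$\cB F=\lim_{K\to\infty}K^{-1}e^{K\cB}F\in\mathcal C_t.$$
Here and below we use that strong convergence of uniformly bounded operators is uniform on compact sets. Define
$$\cK_t=\{v\in C(Z;L^2):(0,v)\in\mathcal C_t\},\qquad S_\tau=\frac{\sin(\tau\sqrt{-A})}{\sqrt{-A}}.$$

\begin{Lemma}\label{lem-elem}
a) If $v\in\cK_t$ and $\tau>0$, then $\mu S_\tau v\in\cK_{t+\tau}$.

b) If $v\in\cK_t$ and $a\in C(Z;\R)$, then $(1+a\mu)v\in\cK_t$.

c) Let $v_j\in\cK_{t_j}$ be equicontinuous on $Z$, with $t_j\to t>0$. If $v_j(z)\rightharpoonup v(z)$ weakly in $L^2$ for every $z$, then $\mu v\in\cK_t$.
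\end{Lemma}

\begin{proof}
Part a) follows from $\cB e^{\tau\cA}(0,v)=(0,\mu S_\tau v)$. For b), as $\tau\to0$,
$$e^{(a/\tau)\cB}e^{\tau\cA}(0,v)=\bigl(S_\tau v,\ \cos(\tau\sqrt{-A})v+a\mu\,\tau^{-1}S_\tau v\bigr)\to\bigl(0,(1+a\mu)v\bigr)$$
in $X^1$. For c), the operator $S_\tau$ is compact on $L^2$, so $\mu S_\tau v_j\to\mu S_\tau v$ uniformly on $Z$. By a), $\tau^{-1}\mu S_\tau v\in\cK_{t+\tau}$. Now let $\tau\to0$.
\end{proof}

\subsection{Multiplication by bounded functions}\hfill

Call a subspace $E\subset L^\infty$ a \emph{space of multipliers} if $gv\in\cK_t$ for all $t>0$, all $v\in\cK_t$ and all affine $g:Z\to E$. By dominated convergence, applied to the finitely many coefficients of $g$, the a.e.\ limits of bounded sequences of $E$ again form a space of multipliers.

\begin{Lemma}\label{lem-mult}
$L^\infty$ is a space of multipliers. Moreover, $S_\tau\cK_t\subset\cK_{t+\tau}$.
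\end{Lemma}

\begin{proof}
\emph{Step 1: functions of $\mu$.} Let $f_z$ be real polynomials, affine in $z$, with $f_z(0)=0$. Fix $B>\max_{z\in Z,\,|m|\le1}|f_z(m)|$. Let $N$ be a multiple of $4$ larger than their degrees, and put
$$P_{N,z}=f_z+B\,\mathsf T_N.$$
This polynomial has degree $N$ and alternates in sign at the $N+1$ extremal points of $\mathsf T_N$ in $[-1,1]$. It therefore has $N$ simple real roots, which depend continuously on $z$. Since $P_{N,z}(0)=B$,
$$P_{N,z}(m)=B\prod_{j=1}^N(1+a_j(z)m),\qquad a_j\in C(Z;\R).$$
If $v\in\cK_t$, Lemma \ref{lem-elem} b) gives $P_{N,z}(\mu)v\in\cK_t$. By \eqref{RL} and Lemma \ref{lem-elem} c), $\mu f_z(\mu)v\in\cK_t$.

Thus the polynomials in $\mu$ divisible by $\mu^2$ form a space of multipliers. They approximate uniformly every $f(\mu)$ with $f$ continuous and $f(0)=0$. Since $\mu\ne0$ a.e., it follows that $\{f(\mu):f\in C[-1,1]\}$ is a space of multipliers. Multiplying by $\mu/(\mu^2+\varepsilon)$ and letting $\varepsilon\to0$, we can now remove the factor $\mu$ from the conclusions of Lemma \ref{lem-elem} a) and c).

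\emph{Step 2: functions of $\mu$ and $|\mu_r|$.} Write $\sinc s=(\sin s)/s$. For $j\in\mathbb Z$, consider the nonnegative self-adjoint operators $A_N=-N^{-2}e^{-ijN\mu}Ae^{ijN\mu}$. For $\varphi\in C_c^\infty(0,1)$, we have $A_N\varphi\to j^2\mu_r^2\varphi$ in $L^2$. Such functions form a core for the bounded operator $j^2\mu_r^2$, so the resolvents converge strongly. Hence so do bounded continuous functions of $A_N$, and
$$e^{-ijN\mu}\,NS_{1/N}\,e^{ijN\mu}=\sinc\sqrt{A_N}\longrightarrow\sinc(j\mu_r)\quad\text{strongly in }L^2.$$
Let $v\in\cK_t$, and let $a_{1,z},\dots,a_{J,z}\in C[-1,1]$ be affine in $z$. By Step 1,
$$v_N=2\Bigl(\sum_{l=1}^J\cos(lN\mu)\Bigr)NS_{1/N}\Bigl(\sum_{j=1}^J\cos(jN\mu)\,a_{j,z}(\mu)\,v\Bigr)\in\cK_{t+1/N}.$$
This sequence is equicontinuous on $Z$. By the preceding limit and \eqref{RL}, it converges weakly to $\sum_ja_{j,z}(\mu)\sinc(j\mu_r)v$, which therefore belongs to $\cK_t$.

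Now $\sinc(js)$ is the product of $\sinc s$ with a polynomial of degree $j-1$ in $\cos s$. So these functions span a dense subspace of $C[0,1]$. Setting $\Gamma=(\mu,|\mu_r|)$, we conclude that $\{G\circ\Gamma:G\in C([-1,1]\times[0,1])\}$ is a space of multipliers.

\emph{Step 3: bounded functions.} Let $g\in L^\infty$. By (H) and Lusin's theorem, there are compact sets $E_j\subset(0,1]$, of measure at least $1-2^{-j}$, on which $g$ is continuous and $\Gamma$ is one-to-one. Tietze's theorem gives uniformly bounded continuous functions $G_j$ with $G_j\circ\Gamma=g$ on $E_j$. Then $G_j\circ\Gamma\to g$ a.e.
\end{proof}

\subsection{Spreading of the support}\hfill

\begin{Lemma}\label{lem-spread}
If $t>\rho(W_0)$, then $\cK_t$ contains every affine map $Z\to L^2$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem-mult}, it suffices to show that $1\in\cK_t$. We therefore consider only maps independent of $z$. The same lemma shows that if $u\in\cK_s$, then $\mathbf 1_E\in\cK_s$ for every measurable $E\subset\{u\ne0\}$. Sets are described below in the variable $r$.

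Choose $\rho'\in(\rho(W_0),t)$. By compactness, there are finitely many points $r_i\in(0,L)$ with $W_0(r_i)\neq(0,0)$ such that each point of $[0,L]$ lies at distance less than $\rho'$ from one of them. Let $w$ be the free solution with datum $W_0$. Since $w\in C^1(\R;\cH^2)$, we can fix a small $\tau\in(0,t-\rho')$ with $w(\tau,r_i)\ne0$ for all $i$. We have $\cB e^{\tau\cA}W_0\in\mathcal C_\tau$, that is, $\mu w(\tau)\in\cK_\tau$. Hence $\mathbf 1_{O_0}\in\cK_\tau$ for some open set $O_0\Subset(0,L)$ containing all the $r_i$.

Fix $a>0$ with $O_0\subset(a,L-a)$. Let $\sigma<a/2$ be so small that
$$\kappa:=\tfrac12\sigma^2\sup_{r\ge a/2}|U|<\tfrac12.$$
We claim that, for open $O\subset(a,L-a)$, the function $S_\sigma\mathbf 1_O$ is positive at every $r\in(a,L-a)$ with $\dist(r,O)<\sigma$. By \eqref{liouville}, $u(s)=r^{(L-1)/2}S_s\mathbf 1_O$ solves $u_{ss}-u_{rr}=-Uu$, with $u(0)=0$ and $u_s(0)\ge0$. Put $m=\frac12\int_{r-\sigma}^{r+\sigma}u_s(0)>0$. On the backward characteristic triangle with vertex $(\sigma,r)$, d'Alembert's formula gives $\max|u|\le m+\kappa\max|u|$. So $\max|u|\le2m$ there, and $u(\sigma,r)\ge m-2\kappa m>0$.

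Thus $\mathbf 1_O\in\cK_s$ implies $\mathbf 1_{O'}\in\cK_{s+\sigma}$, where $O'$ is the $\sigma$-neighbourhood of $O$ in $(a,L-a)$. Iterating $n$ times with $\sigma=(t-\tau)/n$ and $n$ large, we obtain $\mathbf 1_{(a,L-a)}\in\cK_t$. Finally let $a\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-approx}}\hfill

Choose $\tau>0$ so small that $t-\tau>\rho(W_0)$ and
$$\sup_z\|\tau^{-1}\mu S_\tau g(z)-\mu g(z)\|_{\cH^1}<\varepsilon.$$
By Lemma \ref{lem-spread}, $(0,g/\tau)\in\mathcal C_{t-\tau}$. Take a factor $c$ and controls approximating this family, and extend the controls by zero up to time $t$. Since $\cB:X^1\to X^2$ is bounded, a sufficiently accurate approximation gives
$$\sup_z\|c\,\cB W_z(t)-(0,\mu g(z))\|_{X^2}<\varepsilon.$$
The states $W_z(t)$ form a compact subset of $X^2$. So, for every large $K$, the same inequality holds with $c\,\cB W_z(t)$ replaced by $K^{-1}e^{cK\cB}W_z(t)$.

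Given such a $K$, replace the controls by the constant $cK/\sigma$ on $(t-\sigma,t)$. The final state becomes $e^{\sigma\cA+cK\cB}W_z(t-\sigma)$. As $\sigma\to0$, it tends to $e^{cK\cB}W_z(t)$ in $X^2$, uniformly in $z$. \qed

\section{Control along a standing wave: proof of Proposition \ref{prop-local}}\label{sec-local}

In this section $H$, $\cA_0$ and the spectral quantities refer to $(p_0,\mu_0)$. Put $\bar W=(\bar w,\bar w_t)$ and $\bar v=\omega_1(\phi_1+h\phi_k)$. Since $M$ is odd,
$$\bar W(0)=(0,\bar v),\qquad \bar W(\ell)=(0,-\bar v).$$
Let $\mathcal T=C_c^\infty(\{x\in(0,1):\mu_0(x)\neq0\})$. This space is dense in $L^2$. For $q\in L^2(0,\ell)$ and $z=(z^-,z^+)\in\mathcal T^2$, define
$$\cL q=\int_0^\ell q(t)\,e^{-t\cA_0}(0,\mu_0\bar w(t))\,dt,\qquad \cD(q,z)=\cL q+(0,z^-)-e^{-\ell\cA_0}(0,z^+).$$
Both take values in $X^3$, by Proposition \ref{prop-wp}. The map $\cD$ is the linearization of the connection problem.

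\subsection{Density of the range}\hfill

\begin{Lemma}\label{lem-dense}
The space $\cD\bigl(C_c^\infty(0,\ell)\times\mathcal T^2\bigr)$ is dense in $X^1$.
\end{Lemma}

\begin{proof}
A continuous linear form on $X^1$ can be written
$$\Lambda(w,v)=\langle v,\psi(0)\rangle-\langle w,\psi_t(0)\rangle,$$
where $\psi\in C(\R;L^2)\cap C^1(\R;\cH^{-1})$ solves $\psi_{tt}+H\psi=0$. Then $\Lambda(e^{-t\cA_0}(0,f))=\langle f,\psi(t)\rangle$. If $\Lambda$ vanishes on the given space, we obtain
$$\psi(0)=\psi(\ell)=0,\qquad\langle\mu_0\bar w(t),\psi(t)\rangle=0\quad(0<t<\ell).$$
The first two conditions give $\psi=\sum a_n\sin(\omega_nt)\phi_n$, with square summable coefficients, where $n$ runs over the indices such that $\omega_n/\omega_1\in\Sigma$. The mode $n=0$ is absent because $\lambda_0<\lambda_1=(\pi/\ell)^2$.

For $m=\omega_n/\omega_1\in\Sigma$, set
$$b_m=a_n\beta_{1n},\qquad c_m=\frac hMa_n\beta_{kn}.$$
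Extend $b$ and $c$ to odd sequences on $\mathbb Z$, vanishing outside $\pm\Sigma$. Both are summable. By (S2), $c_m\ne0$ implies $b_m\ne0$. By \eqref{green}, $\beta_{kn}/\beta_{1n}\to\phi_k(1)/\phi_1(1)$, so (S3) gives $|c_m|\le|b_m|$ for large $m$.

With $s=\omega_1t$, the third condition reads
$$\sin s\sum_{m\ge1}b_m\sin ms+\sin Ms\sum_{m\ge1}c_m\sin ms=0\qquad(0<s<\pi).$$
The left side is even and $2\pi$-periodic, so its Fourier coefficients vanish:
\begin{equation}\label{rec}
b_{j-1}-b_{j+1}+c_{j-M}-c_{j+M}=0\qquad(j\in\mathbb Z).
\end{equation}

Suppose that $b_m\ne0$ for some $m\in\Sigma\setminus\{1,M\}$. By (S2), $b_{m\pm2}=0$. Taking $j=m\pm1$ in \eqref{rec} gives
$$b_m=c_{m+M+1}-c_{m-M+1}=c_{m-M-1}-c_{m+M-1}.$$
The indices $m-M\pm1$ differ by $2$ and are not the pair $\pm1$. By (S2), one of the numbers $c_{m-M\pm1}$ is zero. Hence $|b_m|=|c_{m'}|$ for some $m'\in\{m+M-1,m+M+1\}$. In particular $m'>\max(m,M)$ and $b_{m'}\ne0$. Iterating, we find an infinite increasing sequence of indices along which $|b|$ is positive and eventually nondecreasing. This contradicts $b_m\to0$.

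It remains to consider $b_1$ and $b_M$. Since $3$ and $M\pm2$ are not in $\Sigma$, equation \eqref{rec} with $j=2$ gives $b_1=0$, and so $c_1=0$. With $j=M+1$ it gives $b_M=c_{2M+1}-c_1=0$. By (S2), all the $a_n$ vanish, and $\Lambda=0$.
\end{proof}

\subsection{A right inverse with two estimates}\hfill

\begin{Lemma}\label{lem-inverse}
There are a compact interval $I'\subset(0,\ell)$, a finite-dimensional space $F\subset\mathcal T^2$, and a linear map $\mathcal R:X^3\to L^2(I')\times F$ such that $\cD\mathcal R=I$. Moreover, $(q,z)=\mathcal RW$ satisfies
$$\|q\|_{L^2}\le C\|W\|_{X^3},\qquad\|q\|_{H^{-1}(\R)}+|z|\le C\|W\|_{X^2}.$$
\end{Lemma}

\begin{proof}
\emph{Step 1: a moment problem.} Put $y(t)=\mu_0'(1)\bar w(t,1)$. By (S1) and (S3), $y\ne0$ for $|t-\ell/2|\le L$. We can therefore choose a nonnegative $\chi\in C_c^\infty(0,\ell)$, equal to $1$ on an interval $I_0$ of length greater than $T_0$, such that $y\ne0$ on $\supp\chi$.

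Set $\omega_{-n}=-\omega_n$. Since $\omega_{n+1}-\omega_n\to2\pi/T_0$, both Ingham inequalities hold on $I_0$ for the family $(\omega_n)_{|n|>n_0}$, if $n_0$ is large. Let $h^j$ be the space of sequences indexed by $|n|>n_0$ with $\sum|\omega_n|^{2j}|d_n|^2<\infty$. Define
$$\mathsf Nc=\chi\sum c_ne^{i\omega_nt},\qquad\mathsf Mf=\Bigl(\int fe^{-i\omega_nt}\,dt\Bigr)_n.$$
For each integer $j$, the map $\mathsf N:h^j\to H^j(\R)$ is bounded. So is $\mathsf M:H^j(\R)\to h^j$, on elements supported in $[0,\ell]$. This follows from \eqref{ingham} and differentiation if $j\ge0$, and from duality if $j<0$.

The operator $G=\mathsf M\mathsf N$ is self-adjoint and coercive on $h^0$. Let $U_s$ be multiplication by $(e^{i\omega_ns})_n$. The operator $U_sGU_{-s}$ is obtained from $G$ by translating $\chi$, so it is a smooth function of $s$ in operator norm. Differentiating the identity
$$U_sG^{-1}d=(U_sGU_{-s})^{-1}U_sd$$
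shows that $G^{-1}$ is bounded on $h^1$ and $h^2$. By duality it is bounded on $h^{-1}$ and $h^{-2}$. Thus
$$R_0d=y^{-1}\,\mathsf NG^{-1}d$$
solves $\mathsf M(yR_0d)=d$, and $R_0:h^j\to H^j(\R)$ is bounded for $j=0,-1,-2$. Also, $R_0d$ is real when $d_{-n}=\overline{d_n}$.

\emph{Step 2: high modes.} For $W=(w,v)$ and $|n|>n_0$, put
$$d_n(W)=\frac{\lambda_{|n|}}{\phi_{|n|}(1)}\bigl(\langle v,\phi_{|n|}\rangle+i\omega_n\langle w,\phi_{|n|}\rangle\bigr).$$
For $s=1,2,3$, this identifies the high modes of $X^s$ with the sequences in $h^{s-3}$ such that $d_{-n}=\overline{d_n}$. By \eqref{green},
$$d_n(\cL q)=\int_0^\ell q(t)\bigl(y(t)+\varepsilon_{|n|}\sin\omega_1t+\varepsilon'_{|n|}\sin\omega_kt\bigr)e^{-i\omega_nt}\,dt,$$
with real numbers $\varepsilon_n,\varepsilon_n'\to0$. Compress the operator $d\mapsto(d_n(\cL R_0d))_n$ to the indices $|n|>n_1$. For large $n_1$, the result is within $1/2$ of the identity on $h^0$, $h^{-1}$ and $h^{-2}$. It can then be inverted on all three spaces by the same Neumann series.

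We obtain a linear map $R_1:X^3\to L^2(\supp\chi)$ such that
$$\|R_1W\|_{H^{s-3}(\R)}\le C\|W\|_{X^s}\quad(s=1,2,3),\qquad d_n(\cL R_1W)=d_n(W)\quad(|n|>n_1).$$
This map vanishes on $E=\bigl(\operatorname{span}(\phi_0,\dots,\phi_{n_1})\bigr)^2$.

\emph{Step 3: low modes.} The map $\Pi=I-\cL R_1$ takes values in $E$ and is the identity on $E$. The low modes of $\cL q$ are integrals of $q$ against smooth functions, so $\Pi$ extends continuously to $X^1$. By Lemma \ref{lem-dense}, $\Pi\cD$ maps $C_c^\infty(0,\ell)\times\mathcal T^2$ onto the finite-dimensional space $E$. Let $R_2$ be a linear right inverse of this map, and set
$$\mathcal RW=R_2\Pi W+\bigl(R_1(W-\cD R_2\Pi W),\,0\bigr).$$
Then $\cD\mathcal RW=\cD R_2\Pi W+(I-\Pi)(W-\cD R_2\Pi W)=W$. The remaining claims follow from the properties of $R_1$ and from the finite rank of $R_2$.
\end{proof}

\subsection{The nonlinear problem (fixed point argument)}\hfill

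\begin{Lemma}\label{lem-fixed}
Let $\eta>0$ be small enough and $Z=\{z\in F:|z|\le\eta\}$. Assume that $\|\mu-\mu_0\|_\cP\le\eta^2$, that $W^\pm:Z\to X^3$ are continuous, and that
$$\sup_{z\in Z}\|W^\pm(z)-(0,\mp\bar v+z^\pm)\|_{X^2}\le\eta^2.$$
Then, for some $z\in Z$, a control in $L^2(0,\ell)$ steers \eqref{eq} from $W^-(z)$ to $W^+(z)$.
\end{Lemma}

\begin{proof}
The constants $C$, and those implicit in $O(\cdot)$, will not depend on $\eta$, $\mu$ or $W^\pm$. Let $z\in Z$, and let $q\in L^2(I')$ satisfy $\|q\|_{H^{-1}(\R)}\le\eta$. Let $W=(w,w_t)$ be the solution with potential $\mu$, control $p_0+q$ and datum $W^-(z)$. We seek a zero of
$$\cE(q,z)=e^{-\ell\cA_0}\bigl(W(\ell)-W^+(z)\bigr)\in X^3.$$

\emph{Step 1: estimate in $X^2$.} Put $Q(t)=\int_0^tq$. Since $q$ is supported in $I'$,
$$\|Q\|_{L^2(0,\ell)}+|Q(\ell)|\le C\|q\|_{H^{-1}(\R)}.$$
Set $\mathcal J_\mu(w,v)=(\mu w,-\mu v)$. The function $Y=(w,w_t-Q\mu w)$ belongs to $C([0,\ell];X^2)$ and solves
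\begin{equation}\label{Y}
\dot Y=\cA_0Y+Q\mathcal J_\mu Y+\bigl(0,\,(p_0(\mu-\mu_0)-Q^2\mu^2)w\bigr),\qquad Y(0)=W^-(z).
\end{equation}
Consider the Duhamel operator associated with the last two terms. We estimate the contribution of $(Q\mu w,0)$ by Proposition \ref{prop-wp} a), and the remaining terms in $L^1(0,\ell;X^2)$ by \eqref{mult}. This shows that the operator has norm $O(\eta)$ on $C([0,\ell];X^2)$, and depends continuously on $Q\in L^2$ in operator norm. Therefore
\begin{equation}\label{Yclose}
\sup_t\|Y(t)-\bar W(t)\|_{X^2}\le C\eta,
\end{equation}
and $\cE$ is continuous from $H^{-1}(\R)\times F$ to $X^2$ on the set under consideration.

Inserting \eqref{Yclose} into Duhamel's formula for \eqref{Y}, we get, in $X^2$,
$$e^{-\ell\cA_0}Y(\ell)=(0,\bar v+z^-)+\int_0^\ell Q\,e^{-t\cA_0}\mathcal J_{\mu_0}\bar W\,dt+O(\eta^2).$$
The integral equals $\cL q$. Indeed, one integrates by parts using
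$$\frac d{dt}\,e^{-t\cA_0}(0,\mu_0\bar w)=-e^{-t\cA_0}\mathcal J_{\mu_0}\bar W,\qquad\bar w(0)=\bar w(\ell)=0.$$
Moreover $W(\ell)-Y(\ell)=Q(\ell)(0,\mu w(\ell))=O(\eta^2)$, because $w(\ell)=O(\eta)$ in $\cH^2$. Since $e^{-\ell\cA_0}(0,-\bar v)=(0,\bar v)$, we conclude that
\begin{equation}\label{weak}
\|\cE(q,z)-\cD(q,z)\|_{X^2}\le C\eta^2.
\end{equation}

\emph{Step 2: estimate in $X^3$.} Duhamel's formula for $W$ reads
$$e^{-\ell\cA_0}W(\ell)=W^-(z)+\cL q+\int_0^\ell e^{-t\cA_0}\bigl(0,\,q(\mu w-\mu_0\bar w)+p_0(\mu-\mu_0)w\bigr)dt.$$
By \eqref{mult} and \eqref{Yclose}, $\|\mu w-\mu_0\bar w\|_V\le C\eta$. Proposition \ref{prop-wp} a) then gives
\begin{equation}\label{strong}
\|\cE(q,z)-\cD(q,z)\|_{X^3}\le C\eta\|q\|_{L^2}+C\Bigl(1+\max_{z,\pm}\|W^\pm(z)\|_{X^3}\Bigr).
\end{equation}

\emph{Step 3: conclusion.} The convex set
$$\mathcal S=\{(q,z)\in L^2(I')\times Z:\ \|q\|_{H^{-1}(\R)}\le\eta,\ \|q\|_{L^2}\le B\}$$
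is compact in $H^{-1}(\R)\times F$. The map $\Theta=\mathcal R(\cD-\cE)$ is continuous on $\mathcal S$ for this topology, by Step 1 and Lemma \ref{lem-inverse}. First choose $\eta$ small, independently of $\mu$ and $W^\pm$. Then choose $B$ large, depending on $W^\pm$. By \eqref{weak} and \eqref{strong}, $\Theta(\mathcal S)\subset\mathcal S$. Schauder's theorem gives a fixed point, and applying $\cD$ to $(q,z)=\Theta(q,z)$ yields $\cE(q,z)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-local}}\hfill

We first check that $\bar v$ lies in the closure of $\mu_0\cH^1$ in $\cH^1$. Suppose that $u\in\cH^1\cap C[0,1]$ vanishes at all zeros of $\mu_0$. The functions $\operatorname{sgn}(u)(|u|-\varepsilon)_+$ converge to $u$ in $\cH^1$. They vanish near these zeros, so they belong to $\mu_0\cH^1$. If $\alpha<1$, this applies to $u=\bar v$ by (S4).

If $\alpha\ge1$, we first approximate $\bar v$ by bounded truncations. We then multiply by logarithmic cut-offs $\chi_j$, which vanish near $0$, increase to $1$ on $(0,1]$, and satisfy $\int x^\alpha|\chi_j'|^2\to0$. The preceding argument applies to the resulting functions.

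Fix $\eta$ and $Z$ as in Lemma \ref{lem-fixed}. Choose $g\in\cH^1$ with $\|\mu_0g-\bar v\|_{\cH^1}\le\eta^2/3$, and put
$$g^\pm(z)=\mp g+z^\pm/\mu_0.$$
If $\mu$ is close enough to $\mu_0$, then $\|(\mu-\mu_0)g^\pm(z)\|_{\cH^1}\le\eta^2/3$ on $Z$. Lemma \ref{lem-fixed} now gives $(C_\ell)$ with $\varepsilon=\eta^2/3$. \qed

\section{Existence of standing waves: proof of Proposition \ref{prop-waves}}\label{sec-waves}

\subsection{Choice of the constant control}\hfill

\begin{Lemma}\label{lem-p0}
Let $\mu_*\in\cP$ satisfy $\mu_*'(1)\ne0$, and let $T_1>T_0$. There are a compact interval $J$ with endpoints $p_\pm$ and a bounded neighbourhood $\mathcal U$ of $\mu_*$ with the following properties.

a) On $J\times\mathcal U$, conditions {\rm(S1)} and {\rm(S2)} hold, $\omega_1$ stays in a compact subset of $(\pi/T_1,\pi/T_0)$, and $\phi_1(1)$ is bounded away from zero.

b) There are odd integers $M_k\to\infty$ such that, for all large $k$,
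$$\pm(\omega_k-M_k\omega_1)>0\quad\text{on }\{p_\pm\}\times\mathcal U.$$
\end{Lemma}

\begin{proof}
First take $\mu=\mu_*$. At $p_0=0$, \eqref{Omega} gives $\lambda_1>(\pi/T_0)^2$. There is an interval on which $\mu_*$ has a strict constant sign. Using two independent test functions supported there, the min-max principle shows that $\lambda_1\to-\infty$ as $p_0$ tends to $+\infty$ or to $-\infty$. Thus $\lambda_1$ vanishes somewhere, and $\omega_1\in(\pi/T_1,\pi/T_0)$ on some open interval of values of $p_0$.

The analytic function $\beta_{11}=-\partial_{p_0}\lambda_1$ is not identically zero. Neither are the functions $\lambda_n-m^2\lambda_1$, for $n\ge2$ and $m\in\mathbb N$, because they are positive where $\lambda_1=0$. Choose $p_*$ in the above interval, outside the countable set of zeros of all these functions.

By \eqref{green},
$$\lambda_n\beta_{1n}=\mu'(1)\phi_1(1)\phi_n(1)+\langle f,\phi_n\rangle,\qquad f=H(\mu\phi_1),$$
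and $f\in L^2$ depends continuously on $(p_0,\mu)$. If $f_*$ is its value at $(p_*,\mu_*)$, then
$$|\langle f,\phi_n\rangle|\le\|f-f_*\|_{L^2}+|\langle f_*,\Phi_n\rangle|+\|f_*\|_{L^2}\|\phi_n-\Phi_n\|_{L^2}.$$
By Proposition \ref{prop-spec}, there are $n_0\geq2$ and a neighbourhood of $(p_*,\mu_*)$ on which
$$\beta_{1n}\ne0\quad\text{and}\quad\omega_{n+1}-\omega_n>2\omega_1\qquad(n\ge n_0).$$
For the second inequality we used that the gaps tend to $2\pi/T_0$. Shrink the neighbourhood so that $\beta_{11}\neq0$ and $\omega_n/\omega_1\notin\mathbb N$ for $2\le n\le n_0$. Then (S2) holds, and a) follows on a small product $J\times\mathcal U$.

Since $\beta_{11}\ne0$, we can label the endpoints of $J$ and shrink $\mathcal U$ so that, for some $0<a<b$, we have $\omega_1<a$ on $\{p_+\}\times\mathcal U$ and $\omega_1>b$ on $\{p_-\}\times\mathcal U$. Let $M_k$ be an odd integer nearest to $2\Omega_k/(a+b)$. Then b) follows from $\omega_k=\Omega_k+O(1/k)$.
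\end{proof}

On $J\times\mathcal U$, the inequality in (S3) holds with $M=M_k$ for all large $k$, provided that $h$ stays bounded. It remains to obtain $\omega_k=M_k\omega_1$ and (S4) with bounded $h$.

\subsection{Proof of Proposition \ref{prop-waves}, part a)}\hfill

Apply Lemma \ref{lem-p0} with $\mu_*=\mu$. For each large $k$, the intermediate value theorem gives $p_0\in J$ with $\omega_k=M_k\omega_1$. If $\mu$ has no zero in $I_\alpha$, take $h=0$.

Otherwise, let $x_0\in I_\alpha$ be its zero. We claim that $\Phi_k(x_0)$ does not tend to $0$. At the endpoints this was recalled in section \ref{sec-setting}. At an interior point it follows from \eqref{Phi}, because the increments of the phase $\Omega_k(L-r)$ tend to a number in $(0,\pi)$. By Proposition \ref{prop-spec}, the numbers
$$h=-\phi_1(x_0)/\phi_k(x_0)$$
are therefore well defined and bounded along a subsequence of indices $k$. This choice gives (S4). \qed

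\subsection{Proof of Proposition \ref{prop-waves}, part b)}\hfill

Add to a given potential a small multiple of $r^2$, and then a small constant chosen by Sard's theorem. We obtain a potential $\mu_*$ with $\mu_*'(1)\neq0$, whose zeros $x_1,\dots,x_m$ are finite in number, simple and interior. It suffices to approximate such a $\mu_*$, and by part a) we may assume $m\ge1$. Apply Lemma \ref{lem-p0} to $\mu_*$.

Choose $\chi_i\in C_c^\infty(0,1)$ with disjoint supports and $\chi_i=1$ near $x_i$. For $s=(s_1,\dots,s_m)$ near $(x_1,\dots,x_m)$, the potential
$$\mu_s=\mu_*-\sum_i\mu_*(s_i)\chi_i$$
belongs to $\mathcal U$, and its zeros are exactly the points $s_i$.

By \eqref{Phi} and Proposition \ref{prop-spec}, for large $k$ there are points $s_i^\pm=x_i+O(1/k)$ such that $\pm\phi_k(s_i^\pm)\ge L^{-1/2}$ throughout $J\times\mathcal U$. Fix $h$, independently of $k$, so large that
$$\pm(\phi_1+h\phi_k)(s_i^\pm)>0\quad\text{on }J\times\mathcal U.$$
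Let $p_0$ range over $J$ and each $s_i$ over the segment with endpoints $s_i^\pm$. On this box consider the $m+1$ continuous functions
$$\omega_k-M_k\omega_1,\qquad(\phi_1+h\phi_k)(s_i)\quad(1\le i\le m),$$
computed for $(p_0,\mu_s)$. Each has opposite signs on the corresponding pair of faces. By the Poincar\'e--Miranda theorem they have a common zero. The corresponding $\mu_s$ has an admissible standing wave with $\ell<T_1$, and $\mu_s\to\mu_*$ in $\cP$ as $k\to\infty$. \qed

\section{Global controllability: proof of Theorem \ref{thm-main}}\label{sec-global}

\subsection{Concatenation of the controls}\hfill

\begin{Lemma}\label{lem-concat}
If $\mu$ satisfies {\rm(H)} and has property $(C_\ell)$ for values of $\ell$ arbitrarily close to $T_0$, then $\mu\in\mathcal G$.
\end{Lemma}

\begin{proof}
Assume \eqref{time}. Write $T=t_0+\ell+t_1$, where $t_i>\rho(W_i)$ and $(C_\ell)$ holds with some $Z$, $g^\pm$ and $\varepsilon$. Apply Proposition \ref{prop-approx} to $(W_0,t_0,g^-)$ and to $(\check W_1,t_1,-g^+)$, with the same large $K$. Reverse time in the second family.

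We obtain maps $W^\pm:Z\to X^3$, continuous by Proposition \ref{prop-wp} b), which are $\varepsilon$-close to $(0,\mu g^\pm)$ in $X^2$. For every $z$, the state $W_0$ can be steered to $KW^-(z)$ in time $t_0$, and $KW^+(z)$ can be steered to $W_1$ in time $t_1$. By $(C_\ell)$, for some $z$ a control steers $W^-(z)$ to $W^+(z)$ in time $\ell$. By linearity, the same control steers $KW^-(z)$ to $KW^+(z)$. Concatenate the three controls.
\end{proof}

Part a) of Theorem \ref{thm-main} follows from this lemma and Propositions \ref{prop-local} and \ref{prop-waves} a).

\subsection{Generic potentials}\hfill

By Propositions \ref{prop-local} and \ref{prop-waves} b), for each $j\ge1$ the potentials having property $(C_\ell)$ for some $\ell\in(T_0,T_0+1/j)$ contain a dense open subset of $\cP$. In view of Lemma \ref{lem-concat} and Baire's theorem, it remains to show that (H) holds on a dense $G_\delta$ set.

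Write $\Gamma=(\mu,|\mu_r|)$. Let $N_j(\mu)$ be the compact set of $x\in[1/j,1]$ such that either $\mu'(x)=0$, or $\Gamma(x)=\Gamma(\tilde x)$ for some $\tilde x\in[1/j,1]$ with $|x-\tilde x|\ge1/j$. The set of pairs $(\mu,x)$ with $x\in N_j(\mu)$ is closed, so the measure of $N_j(\mu)$ is upper semicontinuous in $\mu$. Hence the potentials for which all the $N_j(\mu)$ are null form a $G_\delta$ set. They satisfy (H).

To see that this set is dense, fix $\mu$ and consider $\nu=\mu+ar^2+br^4\in\cP$. Fix $r\in(0,L]$. The equation $\nu_r(r)=0$ defines a line in the $(a,b)$ plane. For $\tilde r\in(0,L]\setminus\{r\}$, the equations
$$\nu(r)=\nu(\tilde r),\qquad\nu_r(r)=\pm\nu_r(\tilde r)$$
form a linear system in $(a,b)$ with determinant $2(r^2-\tilde r^2)^2(r\pm\tilde r)\ne0$. Its solution is a locally absolutely continuous function of $\tilde r$, so it describes a null subset of the plane. By Fubini's theorem, for almost every $(a,b)$ all the sets $N_j(\nu)$ are null. This proves part b). \qed

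\section{Optimality of the times: proof of Theorems \ref{thm-neg} and \ref{thm-times}}\label{sec-neg}

\subsection{Proof of Theorem \ref{thm-neg}}\hfill

At the level of $X^3$, the control acts through the product $p(t)w(t,1)$, up to a compact term. It therefore cannot remove a singularity which reaches $x=1$ only at times when $w(t,1)=0$. We detect such singularities by linear forms.

\emph{Step 1: the linear forms.} For $W=(w,v)\in X^3$ and $n\ge1$, put
$$\Lambda_nW=\frac1{\sqrt n}\sum_{k=n}^{2n-1}\Omega_k^2e^{i\Omega_k\delta}\bigl(\langle v,\Phi_k\rangle+i\Omega_k\langle w,\Phi_k\rangle\bigr),\qquad D_n(s)=\sum_{k=n}^{2n-1}e^{i\Omega_ks}.$$
By \eqref{Omega} and comparison with a geometric sum, for $s$ in a bounded interval,
\begin{equation}\label{Dn}
|D_n(s)|\le\frac C{\dist(s,T_0\mathbb Z)}.
\end{equation}

\emph{Step 2: a necessary condition.} Suppose that $p$ steers $W_0\in X^3_\delta$ to $W_1$ in time $T$. Let $y(t)$ be the value of $w(t)$ at $x=1$. This is a $C^1$ function of $t$.

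The usual energy estimate on $\{r>L-\delta+t\}$ shows that $y(t)=0$ for $t\le\delta$. If $W_1\in X^3_\delta$, then likewise $y(t)=0$ for $t\ge T-\delta$. Under either assumption of the theorem, $y$ therefore vanishes on $(\delta+T_0\mathbb Z)\cap[0,T]$. Hence
\begin{equation}\label{ysmall}
|y(t)|\le C\dist(t-\delta,T_0\mathbb Z)\qquad(0\le t\le T).
\end{equation}
Duhamel's formula and \eqref{green}, with $p_0=0$, give
\begin{multline*}
\Lambda_n(e^{-T\cA}W_1-W_0)=\frac1{\sqrt n}\int_0^Tp(t)\Bigl(\sqrt{2/L}\,\mu'(1)\,y(t)D_n(\delta-t)\\
-\sum_{k=n}^{2n-1}e^{i\Omega_k(\delta-t)}\langle A(\mu w(t)),\Phi_k\rangle\Bigr)dt.
\end{multline*}
The first term is $O(n^{-1/2})$, by \eqref{Dn} and \eqref{ysmall}.

By \eqref{mult}, the map $u\mapsto A(\mu u)$ is compact from $\cH^3$ to $L^2$. Its composition with the projection on the modes $k\ge n$ therefore has norm $\gamma_n\to0$. By the Cauchy--Schwarz inequality, the second term is $O(\gamma_n)$.

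The sequence $\varepsilon_n=n^{-1/2}+\gamma_n$ does not depend on the trajectory. We have shown that $W_0-e^{-T\cA}W_1$ belongs to the linear space
$$\mathcal Z=\Bigl\{W\in X^3:\ \sup_n\varepsilon_n^{-1}|\Lambda_nW|<\infty\Bigr\}.$$
So the set in the theorem is contained in a translate of $\mathcal Z\cap X^3_\delta$. By the Banach--Steinhaus theorem, this space is meagre in $X^3_\delta$ if the norms of $\Lambda_n$ on $X^3_\delta$ stay away from zero.

\emph{Step 3: a lower bound for $\Lambda_n$.} Let $g\in C_c^\infty(0,a)$ be nonnegative with integral $1$, and put
$$v_n(r)=n^{-3/2}g\bigl(n(L-\delta-r)\bigr).$$
For large $n$, the states $(0,v_n)$ belong to $X^3_\delta$ and are bounded there. By \eqref{Phi}, for $n\le k<2n$,
$$\langle v_n,\Phi_k\rangle=c_\delta\,n^{-5/2}\bigl(\cos(\Omega_k\delta)+O(a)+O(1/n)\bigr),\qquad c_\delta>0.$$
Consequently
$$\operatorname{Re}\Lambda_n(0,v_n)=c_\delta\,n^{-3}\sum_{k=n}^{2n-1}\Omega_k^2\bigl(\cos^2(\Omega_k\delta)+O(a)+O(1/n)\bigr).$$
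For large $n$,
$$\sum_{k=n}^{2n-1}\cos^2(\Omega_k\delta)=\frac n2+\frac12\operatorname{Re}D_n(2\delta)\ge\frac n3.$$
This is immediate if $\delta=0$, and follows from \eqref{Dn} if $0<2\delta<T_0$. Since $\Omega_k$ is comparable to $n$, a small fixed $a$ gives $\liminf\operatorname{Re}\Lambda_n(0,v_n)>0$. \qed

\subsection{Proof of Theorem \ref{thm-times}}\hfill

The three conditions are sufficient by the definition of $\mathcal G$. Indeed, $\rho=0$ for states with full support, and $\rho<T_0/2$ for every nonzero state. We prove that they are necessary.

a) Let $T\le T_0$. The states of $X^3_0$ which vanish on a given interval with rational endpoints form a proper closed subspace. So the states with full support are residual in $X^3_0$. Choose $W_1$ among them. By Theorem \ref{thm-neg} with $\delta=0$, some $W_0$ with full support cannot be steered to $W_1$.

b) Let $T<\frac32T_0$, and choose $\delta\in[0,L)$ with $T<T_0+\delta$. By Theorem \ref{thm-neg}, some nonzero $W\in X^3_\delta$ cannot be steered to $\check W_0$. Then $\check W$ cannot be reached from $W_0$.

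c) Let $T<2T_0$, and choose $\delta\in[0,L)$ with $T\le T_0+2\delta$. Take any nonzero $W_1\in X^3_\delta$. By Theorem \ref{thm-neg}, some nonzero $W_0\in X^3_\delta$ cannot be steered to $W_1$. \qed

\end{document}
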